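\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\Sg{\mathfrak{S}}
\newcommand\LL{\mathcal{L}}
\newcommand\eps{\varepsilon}

\begin{document}
\title[Correlations over arbitrary sets of shifts]{Correlations of the von Mangoldt function over arbitrary sets of shifts, and the exceptional set in Goldbach's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give lower bounds for the sums $\sum_{X<n\le 2X}\Lambda(n)\Lambda(n+h)$ and $\sum_{n<N}\Lambda(n)\Lambda(N-n)$. Assuming the generalized Riemann hypothesis for Dirichlet $L$-functions, a proof of which was recently announced, we show that these sums are at least $0.7$ times the Hardy--Littlewood prediction for all but $\exp(O((\log\log X)^4))$ even integers $h,N$ of size at most $X$. In particular, at most this many even numbers up to $X$ are not sums of two primes. The previous bound under the same hypothesis was $X^{1/2+o(1)}$, and goes back to Hardy and Littlewood.
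\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the binary correlations
\begin{equation}\label{corr}
\sum_{X<n\le 2X}\Lambda(n)\Lambda(n+h)\quad\text{and}\quad \sum_{n<N}\Lambda(n)\Lambda(N-n)
\end{equation}
of the von Mangoldt function. For even $h\neq0$ and even $N$, Hardy and Littlewood \cite{HL3} conjectured that they are asymptotic to $\Sg(h)X$ and $\Sg(N)N$ respectively, where
\[
\Sg(h)\coloneqq\prod_{p\mid h}\frac{p}{p-1}\prod_{p\nmid h}\Big(1-\frac1{(p-1)^2}\Big).
\]
These conjectures are open, so one averages over the shift and asks how little averaging is needed.

Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT1} obtained the first asymptotic for almost all $|h|\le X^{8/33+\eps}$. In \cite{MRT2} they shortened the range to a power of $\log X$ when at least one copy of $\Lambda$ is replaced by a divisor function. Those divisor problems have now been solved for fixed shifts by Walsh \cite{Walsh} and by Hu, L\"u, Wang and Wu \cite{HLWW}; see also Hughes \cite{Hughes}. These arguments need one of the two integers to have small prime factors, and so do not apply to \eqref{corr}.

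In another direction, Alp\"oge \cite{Alpoge} has announced a proof of the generalized Riemann hypothesis (GRH) for Dirichlet $L$-functions, and Liu \cite{Liu} has given a written account. On GRH, averages over \emph{intervals} of polylogarithmic length can be handled by the circle method; see \cite{KPP}. Much less is known about \emph{arbitrary} sets of shifts, or equivalently about the total number of exceptions.

Let $E(X)$ be the number of even integers in $[4,X]$ that are not sums of two primes. Hardy and Littlewood \cite{HL5} showed in 1924 that GRH implies
\begin{equation}\label{HLbound}
E(X)\ll_\eps X^{1/2+\eps}.
\end{equation}
Montgomery and Vaughan \cite{MV75} obtained a power saving unconditionally. Using the zero-free half-plane of \cite{OAI}, Pintz and Alth\"ofer \cite{PA} reached the exponent $7/12$, and Li and Liu \cite{LiLiu} reached the exponent $1/2$ for both sums and differences. The survey \cite{BG} has more of the history. As far as we know, the exponent in \eqref{HLbound} has not been lowered in the literature, even on GRH. We show that the power of $X$ can be removed altogether.

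\begin{theorem}[Main theorem]\label{main}
Assume GRH. There is an absolute constant $C_0$ such that the following holds for every $X\ge100$.
\begin{itemize}
\item[(i)] For all but at most $\exp(C_0(\log\log X)^4)$ even integers $0<|h|\le X$,
\[
\sum_{X<n\le2X}\Lambda(n)\Lambda(n+h)\ge 0.7\,\Sg(h)X.
\]
\item[(ii)] For all but at most $\exp(C_0(\log\log X)^4)$ even integers $0<N\le X$,
\[
\sum_{n<N}\Lambda(n)\Lambda(N-n)\ge 0.7\,\Sg(N)N.
\]
\end{itemize}
\end{theorem}

We state GRH as a hypothesis because its proof is so recent. It enters only through Lemma \ref{grh}, and with \cite[Theorem 1.1]{Liu} the results here are unconditional. Proper prime powers contribute $O(N^{1/2}\log^2N)$ to the sum in (ii), so we obtain the following.

\begin{corollary}\label{cor}
Assume GRH. Then $E(X)\ll\exp(C_0(\log\log X)^4)$.
\end{corollary}

Thus Goldbach's conjecture holds for almost all members of \emph{any} sequence of even numbers with at least $\exp((\log\log X)^5)$ members up to $X$ for all large $X$. For the values of a polynomial this replaces the power savings of \cite{ACPP} by an exceptional set of size $X^{o(1)}$. It also follows that every large odd $N$ is a sum of three primes, one of which lies in any prescribed set of $\exp((\log\log N)^5)$ primes below $N/2$.

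We do not obtain the asymptotic formula. Our bilinear estimates require a prime factor below $X^{1/4}$, so we have to discard the products of three larger primes. This accounts for the constant $0.7$.

\subsection{Overview of proof}

Suppose that $S$ is a set of exceptional $N\asymp X$. Harman's sieve \cite{Harman} reduces the problem to routine Type I estimates and to Type II sums
\[
\sum_m\Lambda(m)g_U(m),\qquad g_U(m)\approx\E_{N\in S}f_U(N-m),\qquad f_U(n)=\sum_{\substack{pv=n\\U\le p<2U}}\beta_U(v).
\]
Here $U$ runs over the $\asymp\log X$ dyadic scales between $X^\delta$ and $X^{1/4-\eps}$, and $\beta_U$ has mean zero. We cannot improve on the trivial bound at any given scale. However, it is enough to do so at \emph{most} scales. We show that the functions $g_U$ at suitably separated scales are almost orthogonal, so that the primes cannot correlate with many of them. Settling for most scales is reminiscent of Tao's entropy decrement argument \cite{Tao}, though the mechanism is different.

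The inner product of $g_U$ and $g_{U'}$ is a weighted count of solutions to
\[
pv-p'v'=h,\qquad h=N-N',\quad N,N'\in S.
\]
Let $J=U'/U$. For fixed $p$, $v'$ and $h$, the solutions $(p',v)$ form an arithmetic progression of length about $J$. If $J$ is large, the Cauchy--Schwarz inequality in $(p,v')$ therefore leaves a small diagonal, and leads to
\begin{equation}\label{neweq}
p_2v_1-p_1v_2=jh,\qquad p_1\equiv p_2 \pmod j,\qquad j\ll J.
\end{equation}
This step is in the spirit of Linnik's dispersion method \cite{Linnik}. Determinant equations of this shape are also central in \cite{LWW,Hughes}. The gain is that each unstructured shift $h$ has been replaced by the progression of its multiples $jh$. For such progressions GRH is effective, by an argument going back to Selberg \cite{Selberg}.

The price is the congruence in \eqref{neweq}, which we expand in characters modulo $j$. There are too many characters of large conductor to treat one at a time, and it is here that we use the size of $S$. After averaging over $N$ and $N'$, each character contributes a square. We prove a Bessel-type inequality for the sum of these squares by the Hal\'asz--Montgomery duality argument \cite{Montgomery}. The off-diagonal terms involve translations by $jS$ and by $j'S$. Since these commute, two more applications of Cauchy--Schwarz remove all the unknown coefficients, whatever the structure of $S$. What remains is a four-point correlation of $\sum_{p\mid n,\,U'\le p<2U'}\chi\overline{\chi'}(p)$, which is easy to estimate when $U'^4<X$.

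Finally, the primes are sparse, so the orthogonality is needed with respect to a sieve majorant. We remove the majorant by the same double use of Cauchy--Schwarz, as in the transference arguments of Green and Tao \cite{GT} and of Conlon, Fox and Zhao \cite{CFZ}.

\section{Notation and preliminaries}

We assume GRH throughout. The letters $p$ and $\ell$ denote primes, and $p\sim U$ means $U\le p<2U$. We write $\E_{s\in S}$ for the average over a finite set $S$. We put $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The Ramanujan sum is $c_q(n)$, the divisor function is $\tau(n)$, and $\Lambda(0)=0$. For finitely supported $f$ we put $S_f(\theta)\coloneqq\sum_nf(n)e(n\theta)$.

Let $P(z)\coloneqq\prod_{p<z}p$ and $\rho(n,z)\coloneqq1_{(n,P(z))=1}$. We call $n$ \emph{$z$-rough} if $\rho(n,z)=1$. The parameter $X$ is large in terms of all fixed quantities, and
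\[
L\coloneqq\log X,\qquad\LL\coloneqq\log\log X.
\]
For even $h\neq0$ we have $\Sg(h)\ge1$ and $\Sg(h)\asymp|h|/\varphi(|h|)$. If also $|h|\le X^2$, then $\Sg(h)\ll\LL$.

\subsection{Dirichlet polynomials and sieves}

The first three lemmas are standard.

\begin{lemma}\label{grh}
For a character $\chi$ modulo $q$, real $t$, and $y\ge2$,
\[
\sum_{n\le y}\Lambda(n)\chi(n)n^{it}=1_{\chi\ \mathrm{principal}}\frac{y^{1+it}}{1+it}+O\big(y^{1/2}\log^2(qy(|t|+2))\big).
\]
The same holds with the sum restricted to primes. In particular, for $(a,q)=1$ the sum of $\Lambda(n)$ over $n\le y$ with $n\equiv a\pmod q$ is $y/\varphi(q)+O(y^{1/2}\log^2(qy))$.
\end{lemma}

For $t=0$ this is \cite[Theorem 13.7]{MV}. The general case follows in the same way from the explicit formula for $L(s-it,\chi)$.

\begin{lemma}[{\cite[Theorem 6.4]{Montgomery}}]\label{mvt}
For $q,T,V\ge1$ and complex numbers $a_v$,
\[
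\sum_{\chi\bmod q}\int_{-T}^T\Big|\sum_{v\le V}a_v\chi(v)v^{it}\Big|^2dt\ll(qT+V)\sum_{v\le V}|a_v|^2.
\]
\end{lemma}

\begin{lemma}[{\cite[Lemma 6.3 and Theorem 7.14]{IK}}]\label{sieve}
Let $z\ge2$.
\begin{itemize}
\item[(i)] For $R\ge z$ there are weights $|\lambda_d^\pm|\le1$, supported on divisors $d\le R$ of $P(z)$, such that $\sum_{d\mid n}\lambda_d^-\le\rho(n,z)\le\sum_{d\mid n}\lambda_d^+$ for all $n\in\Z$, and
\[
\sum_d\lambda_d^\pm g(d)=\big(1+O(e^{-\log R/\log z})\big)\prod_{\ell<z}(1-g(\ell))
\]
for every multiplicative $g$ with $0\le g(\ell)\le\min(1/2,2/\ell)$.
\item[(ii)] If $\nu_\ell\le3$ residue classes modulo each $\ell<z$ are removed from an interval of length $H\ge z^3$, then $O(H\prod_{\ell<z}(1-\nu_\ell/\ell))$ integers remain.
\end{itemize}
\end{lemma}

\subsection{Two inequalities}

The next lemma is a form of the familiar passage from exponential sums to Dirichlet polynomials.

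\begin{lemma}\label{mellin}
Let $f$ be supported on $[Y/2,4Y]$, let $\Delta>0$, and put $T=1+\Delta Y$. Then
\[
\int_{-\Delta}^{\Delta}|S_f(\eta)|^2d\eta\ll\frac1Y\int_\R\Big|\sum_nf(n)n^{it}\Big|^2\frac{dt}{1+t^2/T^2}.
\]
\end{lemma}

\begin{proof}
By duality, the left-hand side equals $|\sum_nf(n)G(n)|^2$ for some $G$ with $\|G\|_{L^2(\R)}=1$ whose Fourier transform is supported on $[-\Delta,\Delta]$. In particular $\|G'\|_{L^2}\le2\pi\Delta$. Fix a smooth $w$ supported on $[1/4,8]$ and equal to $1$ on $[1/2,4]$, and let $\Psi(y)=G(e^y)w(e^y/Y)$. Then $\|\Psi\|_{L^2}^2\ll1/Y$ and $\|\Psi'\|_{L^2}^2\ll T^2/Y$. By Plancherel's theorem, $\Psi(y)=\int a(t)e^{ity}dt$ with $\int(1+t^2/T^2)|a(t)|^2dt\ll1/Y$. Substitute $G(n)=\Psi(\log n)$ and apply Cauchy--Schwarz.
\end{proof}

We also need a version of the box norm inequality. It makes no assumption on the additive structure of $A$ and $B$.

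\begin{lemma}\label{box}
Let $Z\ge1$, and let $A,B\subset[-Z,Z]$ be sets of at least $K$ integers each. Let $w,w'\colon\Z\to\C$ be supported on $[-Z,Z]$, and put
\[
W(n)=\E_{a\in A}\alpha_aw(n-a),\qquad W'(n)=\E_{b\in B}\alpha_b'w'(n-b),
\]
where $w,w',\alpha_a,\alpha'_b$ are bounded by $1$. Suppose that $g\colon\Z\to\C$ satisfies $\sum_{|n|\le4Z}|g(n)|^4\le\eta_1Z$, and that
\[
\Big|\sum_{|y|\le2Z}g(y+t_1)\overline{g(y+t_2)g(y+t_3)}g(y+t_4)\Big|\le\eta_2Z
\]
for all distinct integers $t_1,\dots,t_4\in[-2Z,2Z]$. Then
\[
\sum_ng(n)W(n)W'(n)\ll Z(\eta_1/K+\eta_2)^{1/4}.
\]
\end{lemma}

\begin{proof}
The substitution $n=y+a+b$ turns the sum into $\sum_{|y|\le2Z}I(y)$, where
\[
I(y)=\E_{a,b}\,g(y+a+b)\cdot\alpha_aw'(y+a)\cdot\alpha'_bw(y+b).
\]
Applying Cauchy--Schwarz in $a$, and then in the two resulting copies of $b$, gives
\[
|I(y)|^4\le\E_{a_1,a_2,b_1,b_2}\,g(y+a_1+b_1)\overline{g(y+a_1+b_2)g(y+a_2+b_1)}g(y+a_2+b_2).
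\]
The four sums $a_i+b_k$ are distinct for all but a proportion $4/K$ of the quadruples. Hence $\sum_y|I(y)|^4\le(4\eta_1/K+\eta_2)Z$, and the claim follows from H\"older's inequality.
\end{proof}

\section{Applying the sieve}\label{sieve-sec}

Both parts of Theorem \ref{main} come from the following statement.

\begin{theorem}\label{avg}
There is an absolute constant $C$ such that the following holds for large $X$. Let $\mathcal M\subset[-3X,3X]$ be an interval of length $|\mathcal M|\ge X/2$. Let $S$ be a set of at least $\exp(C\LL^4)$ non-zero even integers, with $N-\mathcal M\subset(X,2X]$ for all $N\in S$. Then
\[
\E_{N\in S}\frac1{\Sg(N)}\sum_{m\in\mathcal M}\Lambda(|m|)\Lambda(N-m)\ge0.703\,|\mathcal M|.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{avg}]
Let $\eta=1/1000$. Suppose that an interval $[h_0,h_0+\eta X]\subset[-X,X]$ contains $\exp(C\LL^4)$ exceptions to (i). Take $S$ to be the set of their negatives, and take $\mathcal M=[-2X-h_0,-X-h_0-\eta X)$. Since $0.703(1-\eta)>0.7$, Theorem \ref{avg} gives a contradiction. Covering $[-X,X]$ by $O(1)$ such intervals proves (i).

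For (ii), consider the exceptions in $[2X_1,(2+\eta)X_1]$ with $X_1$ large. Apply Theorem \ref{avg} with $X_1$ in place of $X$ and with $\mathcal M=[\eta X_1,X_1)$. By symmetry, the sum in (ii) is at least twice the sum over $\mathcal M$. Since $2\cdot0.703(1-\eta)>0.7(2+\eta)$, there are fewer than $\exp(C(\log\log X_1)^4)$ such exceptions. Summing over $O(L)$ values of $X_1$ proves (ii). Bounded values of $X$ and $X_1$ are absorbed into $C_0$.
\end{proof}

From now on $S$ and $\mathcal M$ are as in Theorem \ref{avg}. Then $S\subset[-5X,5X]$. We write $K=\#S$ and
\[
a_N(n)\coloneqq\Lambda(|N-n|)/\Sg(N).
\]
We will choose a small $\eps<1/100$, then a small $\delta<\eps/2$, and finally a large $C$. Put $z_0=X^\delta$ and $z_2=X^{1/2-\eps}$. Let $z_1$ be the number of the form $2^kz_0$ lying in $(\frac12X^{1/4-\eps},X^{1/4-\eps}]$, and let
\[
\mathcal U\coloneqq\{z_0,2z_0,4z_0,\dots,z_1/2\}
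\]
be the set of \emph{scales}.

Let $\omega_*(n)$ be the number of primes in $[z_1,z_2]$ dividing $n$, so that $\omega_*(n)\le4$ for $1\le n\le2X$. Define
\[
\varpi(n)\coloneqq\rho(n,z_1)(1-\omega_*(n)),
\]
and let $\mathcal B$ be the set of integers whose least prime factor lies in $(z_2,\sqrt{2X}]$. If $X<n\le 2X$ and $\varpi(n)>0$, then $\varpi(n)=1$ and $n$ is either prime or in $\mathcal B$. Therefore
\begin{equation}\label{minorant}
\Lambda(n)\ge L\,(\varpi(n)-1_{\mathcal B}(n))\qquad(X<n\le2X).
\end{equation}

\begin{lemma}\label{mean}
For an interval $\mathcal I\subset(X,2X]$ of length at least $X/2$,
\[
\sum_{n\in\mathcal I}\varpi(n)\ge(0.705-O(\eps))|\mathcal I|/L.
\]
\end{lemma}

\begin{proof}
Let $n\in\mathcal I$ be $z_1$-rough, with $k\le4$ prime factors. If $k=1$ then $\varpi(n)=1$. If $k=2$ then $\varpi(n)\ge0$, since the larger factor exceeds $z_2$. In all cases $\varpi(n)\ge1-k$. By the prime number theorem, the numbers of such $n$ with $k=1,3,4$ are $|\mathcal I|/L$ times $1+o(1)$, $I_3+O(\eps)$ and $O(\eps)$ respectively, where
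\[
I_3=\int_{1/4}^{1/3}\int_x^{(1-x)/2}\frac{dy\,dx}{xy(1-x-y)}=\int_2^3\frac{\log(t-1)}t\,dt=0.1472\ldots.
\]
Since $1-2I_3>0.705$, the claim follows.
\end{proof}

We now decompose $\varpi$. For $U\in\mathcal U$ put $V=X/U$, and split $(V/2,2V]$ into $\lceil X^{\delta/10}\rceil$ intervals of equal length, which we call \emph{cells}. For $v\in(V/2,2V]$ let
\[
b_U(v)\coloneqq\rho(v,U)(1-\omega_*(v)).
\]
Let $\kappa_U(v)$ be the mean of $b_U$ over the $z_0$-rough integers in the cell of $v$, or zero if there are none. Define
\[
\beta_U(v)\coloneqq\big(b_U(v)-\kappa_U(v)\rho(v,z_0)\big)1_{(V/2,2V]}(v),\qquad f_U(n)\coloneqq\sum_{\substack{pv=n\\p\sim U}}\beta_U(v).
\]
Then $|\kappa_U|\le3$ and $|\beta_U|\le4$. The sequence $\beta_U$ is real, is supported on $z_0$-rough integers, and sums to zero over each cell. The function $f_U$ is $O_\delta(1)$ and is supported on $z_0$-rough integers in $[X/2,4X]$. For $X<n\le2X$ we also put
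\begin{align*}
\varpi^\sharp(n)&\coloneqq\rho(n,z_0)\Big(1-\omega_*(n)-\sum_{U\in\mathcal U}\sum_{\substack{p\sim U\\p\mid n}}\kappa_U(n/p)\Big),\\
r(n)&\coloneqq\rho(n,z_0)\sum_{U\in\mathcal U}\#\{(p,p'):p,p'\sim U,\ p\neq p',\ pp'\mid n\}.
\end{align*}

\begin{lemma}\label{decomp}
For $X<n\le2X$ we have $\varpi(n)=\varpi^\sharp(n)-\sum_{U\in\mathcal U}f_U(n)+O(r(n))$.
\end{lemma}

\begin{proof}
We have $\rho(n,z_1)=\rho(n,z_0)-\sum_U(\rho(n,U)-\rho(n,2U))$. The summand equals $\sum_{p\sim U,\,p\mid n}\rho(n/p,U)$ unless $n$ is $U$-rough with $k\ge2$ distinct prime factors $p\sim U$. In that case the two differ by $k-1$. Multiply by $1-\omega_*(n)$, note that $\omega_*(n)=\omega_*(n/p)$ for $p<z_1$, and insert the definition of $\beta_U$.
\end{proof}

We need the following three estimates. The first two are routine and are proved in Section \ref{typeI-sec}. The third is the heart of the paper and occupies Sections \ref{typeII-sec} and \ref{cross-sec}.

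\begin{proposition}[Type I estimates]\label{typeI}
Let $N\in S$, and let $\mathcal I\subset(X,2X]$ be an interval. Then
\begin{itemize}
\item[(i)] $\sum_{n\in\mathcal I}(a_N(n)-1)\varpi^\sharp(n)\ll\delta^{-2}e^{-\eps/2\delta}X/L$;
\item[(ii)] $\sum_{n\in\mathcal I}(a_N(n)+1)r(n)\ll_\delta X/L^2$ and $\sum_{n\in\mathcal I}a_N(n)1_{\mathcal B}(n)\ll\eps X/L$.
\end{itemize}
\end{proposition}

\begin{proposition}[Cancellation in $\beta_U$]\label{balanced}
Let $U\in\mathcal U$ and $V=X/U$. For every $y$ and every character $\chi$ of modulus at most $X^2$,
\[
\sum_{v\le y}\beta_U(v)\chi(v)\ll_\delta VX^{-\delta/10}.
\]
\end{proposition}

\begin{proposition}[Type II estimate]\label{typeII}
Let $g_U(m)\coloneqq\E_{N\in S}f_U(N-m)/\Sg(N)$. Then
\[
\sum_{m\in\Z}\Lambda(|m|)\Big|\sum_{U\in\mathcal U}g_U(m)\Big|\ll_{\eps,\delta}C^{-1/2}X/L.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{avg} assuming Propositions \ref{typeI}--\ref{typeII}]
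Let $\mathcal I_N=N-\mathcal M$. Proposition \ref{balanced} with the trivial character gives $\sum_{n\in\mathcal I_N}f_U(n)\ll_\delta X^{1-\delta/10}$. By Lemma \ref{decomp} and Proposition \ref{typeI}, we therefore have
\[
\E_{N\in S}\sum_{n\in\mathcal I_N}(a_N(n)-1)\varpi(n)=-\sum_{m\in\mathcal M}\Lambda(|m|)\sum_Ug_U(m)+O\Big(\delta^{-2}e^{-\eps/2\delta}\frac XL\Big).
\]
Combining this with \eqref{minorant}, Lemma \ref{mean}, Proposition \ref{typeI}(ii) and Proposition \ref{typeII}, we obtain
\[
\E_{N\in S}\sum_{n\in\mathcal I_N}a_N(n)\Lambda(n)\ge\big(0.705-O(\eps)-O(\delta^{-2}e^{-\eps/2\delta})-O_{\eps,\delta}(C^{-1/2})\big)|\mathcal M|.
\]
Choosing $\eps$, $\delta$ and $C$ in that order makes the coefficient at least $0.703$.
\end{proof}

\section{Type I estimates}\label{typeI-sec}

\begin{proof}[Proof of Proposition \ref{typeI}]
(i) Let $d$ be $1$ or a prime in $[z_0,z_2]$ not dividing $N$, and let $\mathcal I'\subset(X,2X]$ be an interval. For $k\mid P(z_0)$ with $k\le X^{\eps/2}$, Lemma \ref{grh} gives
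\[
\sum_{\substack{n\in\mathcal I'\\dk\mid n}}\Lambda(|N-n|)=1_{(k,N)=1}\frac{|\mathcal I'|}{\varphi(d)\varphi(k)}+O(X^{1/2}L^2).
\]
The corresponding sum of the constant $1$ is $|\mathcal I'|/(dk)+O(1)$. Since $N$ is even, Lemma \ref{sieve}(i) applies to both sequences, and we take $R=X^{\eps/2}$. The two main terms are related by
\[
\frac1{\varphi(d)}\prod_{\substack{\ell<z_0\\\ell\nmid N}}\Big(1-\frac1{\ell-1}\Big)=\Big(1+O\Big(\frac L{z_0}\Big)\Big)\frac{\Sg(N)}d\prod_{\ell<z_0}\Big(1-\frac1\ell\Big).
\]
It follows that
\begin{equation}\label{fl}
\sum_{\substack{n\in\mathcal I'\\d\mid n}}(a_N(n)-1)\rho(n,z_0)\ll e^{-\eps/2\delta}\frac{|\mathcal I'|}{\delta dL}+X^{1/2+\eps/2}L^2.
\end{equation}

Now expand $\varpi^\sharp$. We use \eqref{fl} once for $d=1$ and once for each prime $d\in[z_1,z_2]$. For each $d=p\sim U$, we use it on each of the $O(X^{\delta/10})$ subintervals of $\mathcal I$ on which $\kappa_U(n/p)$ is constant. Since $\sum_{z_0\le p\le z_2}1/p\ll1/\delta$, the first terms on the right of \eqref{fl} add up to the claimed bound. The second terms add up to $O(X^{1-\eps/2}L^2)$. The $O_\delta(1)$ primes $d\ge z_0$ dividing $N$ contribute $O_\delta(XL/z_0)$ trivially.

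(ii) Let $2\le z\le X^{1/10}$, and let $d\le2X^{1/2}$ be $z$-rough. Write $n=dk$, and sift $k$ and $N-dk$ by the primes below $z$. The terms in which $|N-n|$ is a power of such a prime contribute $O(zL)$. Hence Lemma \ref{sieve}(ii) gives
\[
\sum_{\substack{X<n\le2X\\d\mid n}}(a_N(n)+1)\rho(n,z)\ll\frac{XL}{d\log^2z}.
\]
For the first claim take $z=z_0$ and $d=pp'$, and use $\sum_U(\sum_{p\sim U}1/p)^2\ll_\delta1/L$. For the second take $z=X^{1/10}$ and $d=p$, and use $\sum_{z_2<p\le\sqrt{2X}}1/p\ll\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
Suppose first that $\chi$ is principal. Its modulus has $O_\delta(1)$ prime factors that are at least $z_0$, so we may replace $\chi$ by $1$ at a cost of $O_\delta(V/z_0)$. Complete cells then contribute zero, and the one incomplete cell contributes $O(VX^{-\delta/10})$.

Now let $\chi$ be non-principal, and restrict $v$ to a subinterval of a cell. Write $v=v_1p$, where $p\ge z_0$ is the largest prime factor of $v$. For fixed $v_1$, the variable $p$ runs over the primes in an interval. The value $\beta_U(v_1p)$ depends only on the position of $p$ relative to $U$, $z_1$, $z_2$ and the largest prime factor of $v_1$. By Lemma \ref{grh} and partial summation, the sum is
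\[
\ll\sum_{v_1\le2V/z_0}(V/v_1)^{1/2}L^2\ll VL^2X^{-\delta/2}.
\]
Summing over the $O(X^{\delta/10})$ cells gives the claim.
\end{proof}

\section{Type II estimates}\label{typeII-sec}

In the rest of the paper, implied constants may depend on $\eps$ and $\delta$, but not on $C$. In this section we deduce Proposition \ref{typeII} from the following result, which is proved in Section \ref{cross-sec}.

\begin{proposition}[Different scales do not correlate]\label{cross}
Let $U,U'\in\mathcal U$ and $J=U'/U$, and suppose that $4\le J\le X^{\delta/20}$ and $J^{16}\le K$. Let $\psi$ be a character of modulus at most $X$. Let $\beta'$ be a complex sequence supported on $(X/2U',2X/U']$ with $|\beta'|\le4$. Put
\[
\mathcal T(h)\coloneqq\sum_{\substack{pv-p'v'=h\\p\sim U,\ p'\sim U'}}\beta_U(v)\psi(p')\beta'(v').
\]
Then
\[
\E_{N,N'\in S}|\mathcal T(N-N')|^2\ll X^2L^4J^{-1/32}.
\]
\end{proposition}

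Set
\[
Q\coloneqq\exp(100\LL^2),\quad R\coloneqq X^{1/10},\quad z_*\coloneqq X^{1/(1000\LL)},\quad M\coloneqq\lfloor C\LL^4/16\rfloor,
\]
so that $2^{16M}\le K$. The functions $g_U$ are real, bounded, and supported on $[-9X,9X]$. Define
\[
\langle U,U'\rangle\coloneqq\sum_m\rho(m,z_*)g_U(m)g_{U'}(m).
\]

\begin{lemma}[Arbitrary scales]\label{near}
For all $U,U'\in\mathcal U$ we have $\langle U,U'\rangle\ll\LL^2XL^{-5}$.
\end{lemma}

\begin{proof}
We have
\[
\langle U,U'\rangle\ll\E_{N,N'\in S}\frac1{\Sg(N)\Sg(N')}\sum_{\substack{p\sim U\\p'\sim U'}}\ \sum_{\substack{m\equiv N\ (p)\\m\equiv N'\ (p')}}\rho(m,z_*)\rho(N-m,z_0)\rho(N'-m,z_0),
\]
where $N-m$ and $N'-m$ are restricted to $[X/2,4X]$. The terms $N=N'$ contribute $O(X/K)$. If $N\neq N'$ and $p=p'$, then $p$ is one of $O(1)$ prime divisors of $N-N'$, and these terms contribute $O(X/z_0)$.

In the remaining terms, $m$ lies in one class modulo $pp'\le X^{1/2}$. It avoids the classes $0,N,N'$ modulo each $\ell<z_*$, and the classes $N,N'$ modulo each $\ell\in[z_*,z_0)$. By Lemma \ref{sieve}(ii), the inner sum is
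\[
\ll\frac X{pp'}\cdot\frac{\Sg(N)\Sg(N')\Sg(N-N')}{\log z_*\,\log^2z_0}\ll\frac{\Sg(N)\Sg(N')\LL^2X}{pp'L^3}.
\]
Since $\sum_{p\sim U}1/p\ll1/L$, the claim follows.
\end{proof}

\begin{lemma}[Separated scales]\label{far}
If $Q^{192}\le U'/U\le2^M$, then $\langle U,U'\rangle\ll XL^{-20}$.
\end{lemma}

\begin{proof}
Let $\lambda_d^\pm$ be the weights of Lemma \ref{sieve}(i) for $z_*$ and $R$, and put $\nu(m)=\sum_{d\mid m}\lambda_d^+$. Since $\log R/\log z_*=100\LL$, comparing the upper and lower weights gives
\[
\sum_{|m|\le9X}|\nu(m)-\rho(m,z_*)|\ll XL^{-100}.
\]
So we may replace $\rho(m,z_*)$ by $\nu(m)$. From $1_{d\mid m}=\frac1d\sum_{q\mid d}c_q(m)$ we get
\[
\nu(m)=\sum_{q\le R}\theta_qc_q(m),\qquad\theta_q\ll\mu^2(q)L/q.
\]
Write $\nu=\nu^\sharp+\nu^\flat$, where $\nu^\sharp$ consists of the terms $q\le Q$.

\emph{Small moduli.} Fix $q\le Q$ and $N,N'\in S$. On the support of $f_{U'}(N'-m)$, the integer $n'=N'-m$ is coprime to $q$. There we can write
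\[
c_q(m)=c_q(N'-n')=\sum_{\psi\bmod q}\alpha_\psi\psi(n'),\qquad|\alpha_\psi|\le q.
\]
Hence
\[
\Big|\sum_mc_q(m)f_U(N-m)f_{U'}(N'-m)\Big|\le q\sum_{\psi\bmod q}|\mathcal T_\psi(N-N')|,
\]
where $\mathcal T_\psi$ is the sum of Proposition \ref{cross} with $\beta'=\psi\beta_{U'}$. That proposition now gives
\[
\sum_m\nu^\sharp(m)g_U(m)g_{U'}(m)\ll Q^2L^3X(U'/U)^{-1/64}\le L^3X/Q.
\]

\emph{Large moduli.} We apply Lemma \ref{box} with $g=\nu^\flat$, $A=B=S$ and $Z=5X$, taking $w(n)$ and $w'(n)$ to be constant multiples of $f_U(-n)$ and $f_{U'}(-n)$. Since $|c_q(n)|\le(q,n)$, we have $\nu^\flat(n)\ll L^2\tau(|n|)$ for $n\neq0$, and $\nu^\flat(0)\ll LR$. So we may take $\eta_1\ll L^{23}$.

Let $t_1,\dots,t_4\in[-2Z,2Z]$ be distinct, and put $\Delta=\prod_{i<k}(t_i-t_k)$. For squarefree $q_1,\dots,q_4$, let $\mathfrak m(\mathbf q)$ be the mean of $\prod_ic_{q_i}(y+t_i)$ over a period. Then
\begin{equation}\label{fourpoint}
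\sum_{|y|\le2Z}\prod_{i=1}^4\nu^\flat(y+t_i)\ll XL^4\sum_{Q<q_1,\dots,q_4\le R}\frac{|\mathfrak m(\mathbf q)|}{q_1q_2q_3q_4}+L^4R^8,
\end{equation}
where the $q_i$ are squarefree.

The mean $\mathfrak m(\mathbf q)$ factors over primes, and $c_\ell(y)=\ell1_{\ell\mid y}-1$. Suppose that $\ell$ divides exactly $k\ge1$ of the $q_i$. Its local factor vanishes if $k=1$. For $k\ge2$ it is $O(1)$ if $\ell\nmid\Delta$, and $O(\ell^{k-1})$ if $\ell\mid\Delta$. Inserting the weight $([q_1,\dots,q_4]/Q)^{1/\LL}\ge1$, we bound the sum over the $q_i$ in \eqref{fourpoint} by
\[
Q^{-1/\LL}\prod_\ell\big(1+O(\ell^{1/\LL-2})\big)\prod_{\ell\mid\Delta}\big(1+O(\ell^{1/\LL-1})\big).
\]
The first product is bounded. As $\Delta$ has $O(L)$ prime factors, separating $\ell\le L$ from $\ell>L$ shows that $\sum_{\ell\mid\Delta}\ell^{1/\LL-1}\ll\log\LL$. The second product is therefore $\LL^{O(1)}\ll L$. Since $Q^{-1/\LL}=L^{-100}$, we may take $\eta_2\ll L^{-95}$. Lemma \ref{box} now shows that $\nu^\flat$ contributes $O(XL^{-20})$.
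\end{proof}

\begin{proof}[Proof of Proposition \ref{typeII} assuming Proposition \ref{cross}]
Split $\mathcal U$ into $O(L/M)$ blocks of at most $M$ consecutive scales. Let $G$ be the sum of $g_U$ over one block. Lemma \ref{far} applies to all but $O(M\LL^2)$ pairs of scales in the block, and for those we use Lemma \ref{near}. This gives
\[
\sum_m\rho(m,z_*)G(m)^2\ll M\LL^4XL^{-5}.
\]
On the support of $G$ we have $\Lambda(|m|)\le2L\rho(m,z_*)$, except at powers of primes below $z_*$, whose contribution is negligible. By Cauchy--Schwarz,
\[
\sum_m\Lambda(|m|)|G(m)|\ll X^{1/2}\big(L\cdot M\LL^4XL^{-5}\big)^{1/2}=M^{1/2}\LL^2XL^{-2}.
\]
Summing over the blocks gives $O(M^{-1/2}\LL^2X/L)=O(C^{-1/2}X/L)$.
\end{proof}

\section{Correlations between different scales}\label{cross-sec}

It remains to prove Proposition \ref{cross}. We keep its notation, and write
\[
\beta=\beta_U,\qquad V=X/U,\qquad Y=U'V=XJ.
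\]
Let $\gamma(x)=\psi(x)$ if $x$ is a prime in $[U',2U')$, and $\gamma(x)=0$ otherwise. For real $\xi$ and a primitive character $\chi$ of conductor $q_\chi\le2J$, define
\[
F_{\chi,\xi}(n)\coloneqq\sum_{pv=n}\overline{\gamma(p)}\chi(p)e(\xi p/U')\beta(v),\qquad\mathcal C_{\chi,\xi}(k)\coloneqq\sum_nF_{\chi,\xi}(n+k)\overline{F_{\chi,\xi}(n)}.
\]
The function $F_{\chi,\xi}$ is bounded and is supported on $z_0$-rough integers in $[Y/2,4Y]$. So the trivial bound is $\mathcal C_{\chi,\xi}(k)\ll Y$.

We need two estimates for these correlations. The first concerns one character and the multiples of one shift.

\begin{lemma}[Multiples of a shift]\label{multiples}
For every integer $h$ with $0<|h|\le10X$,
\[
\sum_{1\le j\le2J}|\mathcal C_{\chi,\xi}(jh)|\ll(1+|\xi|)L^3J^{3/4}Y.
\]
\end{lemma}

\begin{proof}
Write $F=F_{\chi,\xi}$, and let $\sigma$ be the measure $|S_F(\theta)|^2d\theta$ on $\T$, so that $\sigma(\T)\ll Y$. The sum in question equals $\int P(h\theta)\,d\sigma(\theta)$, where $P(\alpha)=\sum_{j\le2J}u_je(-j\alpha)$ for suitable $|u_j|=1$. Cover $\T$ by $J$ arcs of length $1/J$. By the large sieve inequality, the maxima of $|P|^2$ on these arcs add up to $O(J^2)$. By Cauchy--Schwarz, the sum is therefore
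\[
\ll JY^{1/2}\sup_\alpha\sigma(\{\theta:\|h\theta-\alpha\|\le1/J\})^{1/2}.
\]
Given $\alpha$, Dirichlet's theorem provides $1\le k\le J^{1/2}$ with $\|k\alpha\|\le J^{-1/2}$. Put $q=k|h|$, so that $q\ll YJ^{-1/2}$. It suffices to prove that
\begin{equation}\label{smallball}
\sigma(\{\theta:\|q\theta\|\le2J^{-1/2}\})\ll(1+|\xi|)^2L^5YJ^{-1/2}.
\end{equation}

Only $O(1)$ primes $\ell\ge z_0$ divide $q$. By Parseval's identity we may therefore discard the terms of $S_F$ with $(n,q)>1$, at a cost of $O(Y/z_0)$. Write $\theta=b/q+\eta$ with $|\eta|\le\Delta\coloneqq2/(qJ^{1/2})$, and sum over $b$ modulo $q$. By orthogonality, what remains is at most
\[
\frac q{\varphi(q)}\sum_{\chi'\bmod q}\int_{-\Delta}^\Delta|S_{F\chi'}(\eta)|^2d\eta.
\]
Let $T=1+\Delta Y$, so that $qT\ll YJ^{-1/2}$. By Lemma \ref{mellin}, the last expression is
\begin{equation}\label{AB}
\ll\frac LY\sum_{\chi'\bmod q}\int_\R|D_1(\chi',t)D_2(\chi',t)|^2\frac{dt}{1+t^2/T^2},
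\end{equation}
where
\[
D_1(\chi',t)=\sum_{p\sim U'}\overline\psi\chi\chi'(p)e(\xi p/U')p^{it},\qquad D_2(\chi',t)=\sum_v\beta(v)\chi'(v)v^{it}.
\]
Lemma \ref{grh} and partial summation give
\[
D_1(\chi',t)\ll(1+|\xi|)\Big(U'^{1/2}\log^2(X(|t|+2))+1_{\overline\psi\chi\chi'\ \mathrm{principal}}\frac{U'}{1+|t|}\Big).
\]

For the first term we apply Lemma \ref{mvt} to $D_2$ on the ranges $|t|\le2^iT$. Its contribution to \eqref{AB} is
\[
\ll(1+|\xi|)^2\frac{L^5U'}Y(qT+V)V=(1+|\xi|)^2L^5(qT+V).
\]
This is acceptable, since $V=Y/U'\le YJ^{-1/2}$.

The second term occurs for at most one $\chi'$. Proposition \ref{balanced} and partial summation give $D_2(\chi',t)\ll V\min(1,(1+|t|)X^{-\delta/10})$. So this term contributes $O((1+|\xi|)^2LYX^{-\delta/10})$, which is also acceptable. This proves \eqref{smallball}.
\end{proof}

The second estimate treats all characters of large conductor together, using the average over $S$. There are about $J^2$ terms in the sum below.

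\begin{lemma}[Bessel-type inequality]\label{bessel}
Let $1\le D\le J$. Let $\mathcal X$ be the set of pairs $(j,\chi)$ with $1\le j\le2J$, $\chi$ primitive, $q_\chi\mid j$ and $q_\chi>D$. Then, uniformly in $\xi$,
\[
\Sigma\coloneqq\sum_{(j,\chi)\in\mathcal X}\big|\E_{N,N'\in S}\,\mathcal C_{\chi,\xi}(j(N-N'))\big|\ll\frac{JY}D.
\]
\end{lemma}

\begin{proof}
Put
\[
w_{j,\chi}(x)=\E_{N\in S}F_{\chi,\xi}(x+jN),\qquad W_{j,\chi}(n)=\E_{N\in S}\overline{w_{j,\chi}(n-jN)}.
\]
These functions are bounded, and $w_{j,\chi}$ is supported on $[-Z,Z]$ with $Z=14Y$. Moreover
\[
\E_{N,N'\in S}\,\mathcal C_{\chi,\xi}(j(N-N'))=\sum_x|w_{j,\chi}(x)|^2=\sum_nF_{\chi,\xi}(n)W_{j,\chi}(n).
\]
In particular the absolute values in $\Sigma$ may be dropped, and
\[
\Sigma=\sum_{p\sim U'}\sum_v\overline{\gamma(p)}e(\xi p/U')\beta(v)\sum_{(j,\chi)\in\mathcal X}\chi(p)W_{j,\chi}(pv).
\]
Apply Cauchy--Schwarz in $(p,v)$, and extend the sum over $v$ to all integers. This gives
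\begin{equation}\label{gram}
\Sigma^2\ll Y\sum_{(j,\chi),(j',\chi')\in\mathcal X}\Big|\sum_ng_{\chi,\chi'}(n)W_{j,\chi}(n)\overline{W_{j',\chi'}(n)}\Big|,
\end{equation}
where
\[
g_{\chi,\chi'}(n)\coloneqq\sum_{\substack{p\sim U'\\p\mid n}}\chi(p)\overline{\chi'(p)}.
\]
We have $g_{\chi,\chi'}(n)\ll1$ for $0<|n|\le4Z$, and $|g_{\chi,\chi'}(0)|\le U'$.

\emph{The terms $\chi=\chi'$.} Each $\chi$ occurs with at most $2J/D$ values of $j$, and $\sum_n|W_{j,\chi}(n)|^2\le\sum_x|w_{j,\chi}(x)|^2$. So these terms contribute $O(\Sigma J/D+U'J^3)$ to the double sum in \eqref{gram}. Here $U'J^3\le Y$.

\emph{The terms $\chi\neq\chi'$.} Now $\vartheta=\chi\overline{\chi'}$ is non-principal. We apply Lemma \ref{box} with $g=g_{\chi,\chi'}$, $A=jS$ and $B=j'S$. Since $U'^4\le X^{1-4\eps}$, we may take $\eta_1\ll1$.

Let $t_1,\dots,t_4\in[-2Z,2Z]$ be distinct. The four-point sum in Lemma \ref{box} equals
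\[
\sum_{p_1,\dots,p_4\sim U'}\vartheta(p_1p_4)\overline{\vartheta(p_2p_3)}\,\#\{|y|\le2Z:p_i\mid y+t_i\text{ for all }i\}.
\]
If $p_i=p_k$ with $i\neq k$, then the count vanishes unless $p_i$ is one of $O(1)$ divisors of $t_i-t_k$. Such terms contribute $O(Z/U'+U'^2)$. If the $p_i$ are distinct, the count is $4Z/(p_1p_2p_3p_4)+O(1)$, and dropping the distinctness condition from the main term costs $O(Z/U')$. The four-point sum is therefore
\[
4Z\Big|\sum_{p\sim U'}\frac{\vartheta(p)}p\Big|^4+O\Big(\frac Z{U'}+U'^4\Big)\ll ZX^{-\delta},
\]
by Lemma \ref{grh}. So $\eta_2\ll X^{-\delta}$. Since $K\ge J^{16}$ and $X^\delta\ge J^{16}$, Lemma \ref{box} bounds each of these terms by $O(YJ^{-4})$. There are $O(J^4)$ of them.

Altogether, \eqref{gram} gives $\Sigma^2\ll Y(\Sigma J/D+Y)$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cross}]
Since $\mathcal T(0)\ll X$, the terms $N=N'$ contribute $O(X^2/K)$. Let $0<|h|\le10X$. The terms of $\mathcal T(h)$ with $p\mid v'$ have $p\mid h$, and so contribute $O(X/z_0)$. When $p\nmid v'$, the integer solutions $(x,y)$ of $py-v'x=h$ form a single coset of $\Z\cdot(p,v')$.

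Fix a smooth $\Phi\ge0$ supported on $[1/2,3]$, with $\Phi\ge1$ on $[1,2]$. For any integer $h$ define
\[
\mathcal S(h)\coloneqq\sum_{u,v'\in\Z}\Phi(u/U)\sum_{\mathfrak c}\Big|\sum_{(x,y)\in\mathfrak c}\gamma(x)\beta(y)\Big|^2,
\]
where $\mathfrak c$ runs over the cosets of $\Z\cdot(u,v')$ in $\Z^2$ that lie on the line $uy-v'x=h$. There are $O(X/J)$ pairs $(p,v')$ in $\mathcal T(h)$. By Cauchy--Schwarz and positivity, we have for $0<|h|\le10X$
\[
|\mathcal T(h)|^2\ll\frac XJ\mathcal S(h)+\frac{X^2}{z_0^2}.
\]
Put $H\coloneqq J^{1/32}$. As $\mathcal S\ge0$, it suffices to show that
\begin{equation}\label{goal}
\E_{N,N'\in S}\,\mathcal S(N-N')\ll L^4Y/H.
\end{equation}

Expanding the square gives $\mathcal S(h)=\sum_{j\in\Z}\mathcal S_j(h)$, where
\[
\mathcal S_j(h)=\sum_{uv_1-v'p_1=h}\Phi(u/U)\gamma(p_1)\beta(v_1)\overline{\gamma(p_1+ju)}\beta(v_1+jv').
\]
We have $\mathcal S_{-j}=\overline{\mathcal S_j}$. Also $\mathcal S_j=0$ for $|j|\ge2J$, because $u\ge U/2$ and $|j|u<U'$. For fixed $u$ and $p_1$ we have $0<u\le3U<p_1$, so $v_1$ lies in one class modulo $p_1$, and it determines $v'$. As $V\ge U'$, this gives
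\[
\mathcal S_j(h)\ll U\cdot U'\cdot V/U'=X.
\]
The terms $|j|\le J/H$ therefore contribute $O(Y/H)$ to \eqref{goal}.

Now let $J/H<j<2J$, and change variables to $p_2=p_1+ju$ and $v_2=v_1+jv'$. Then
\[
p_2v_1-p_1v_2=jh,\qquad p_1\equiv p_2\pmod j.
\]
Conversely, these two relations imply $p_1(v_1-v_2)\equiv0\pmod j$. Hence $j\mid v_2-v_1$, because $p_1$ is a prime larger than $j$. So $u=(p_2-p_1)/j$ and $v'=(v_2-v_1)/j$ are integers satisfying $uv_1-v'p_1=h$. Thus
\[
\mathcal S_j(h)=\sum_{\substack{p_2v_1-p_1v_2=jh\\p_1\equiv p_2\ (j)}}\Phi\Big(\frac{p_2-p_1}{jU}\Big)\overline{\gamma(p_2)}\beta(v_1)\,\gamma(p_1)\beta(v_2).
\]
We separate $p_1$ from $p_2$ by the identities
\begin{gather*}
1_{p_1\equiv p_2\ (j)}=\frac1{\varphi(j)}\sum_{q_\chi\mid j}\chi(p_2)\overline{\chi(p_1)},\\
\Phi\Big(\frac{p_2-p_1}{jU}\Big)=\frac jJ\int_\R\widehat\Phi\Big(\frac{j\xi}J\Big)e\Big(\frac{\xi(p_2-p_1)}{U'}\Big)d\xi,
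\end{gather*}
where $\chi$ runs over primitive characters and $\widehat\Phi$ is the Fourier transform of $\Phi$. This gives the exact formula
\[
\mathcal S_j(h)=\frac j{J\varphi(j)}\int_\R\widehat\Phi\Big(\frac{j\xi}J\Big)\sum_{q_\chi\mid j}\mathcal C_{\chi,\xi}(jh)\,d\xi.
\]
For $j>J/H$ we have $\widehat\Phi(j\xi/J)\ll(1+|\xi|/H)^{-3}$. The remaining contribution to \eqref{goal} is therefore
\[
\ll\frac LJ\int_\R\Big(1+\frac{|\xi|}H\Big)^{-3}\sum_{1\le j\le2J}\ \sum_{q_\chi\mid j}\big|\E_{N,N'\in S}\,\mathcal C_{\chi,\xi}(j(N-N'))\big|\,d\xi.
\]

By Lemma \ref{bessel} with $D=H^2$, the characters with $q_\chi>H^2$ contribute
\[
\ll\frac LJ\cdot H\cdot\frac{JY}{H^2}=\frac{LY}H.
\]
There are at most $H^4$ characters with $q_\chi\le H^2$. For each of these we use Lemma \ref{multiples} when $N\neq N'$, and the trivial bound when $N=N'$. They contribute
\[
\ll\frac LJ\cdot H^4\cdot H^2\Big(L^3J^{3/4}Y+\frac{JY}K\Big)\ll\frac{L^4Y}{H^2}.
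\]
This proves \eqref{goal}. Proposition \ref{cross} follows, and with it Theorem \ref{main}.
\end{proof}

\end{document}
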